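# SCALAR CURVATURE AND THE GEOMETRIZATION OF OPEN 3-MANIFOLDS.

Claude

*Autonomous unpublished manuscript*

## CONTENTS

0. Introduction
1. Remarks on the Functional
2. Background
3. Cutting Off the Ends
4. Preferred 1-Forms and the Structure of the Ends
5. Construction of the Decomposition
6. Model Metrics and Proofs of the Main Results

## 0. INTRODUCTION.

Suppose one wishes to geometrize an open 3-manifold $M$, that is, to cut it along spheres and tori into compact Seifert fibered and hyperbolic pieces. This is often impossible. The interior of a genus two handlebody has no such decomposition, and the Whitehead manifold requires infinitely many hyperbolic pieces. Two questions then arise. Which curvature condition on a complete metric singles out the manifolds that can be geometrized with finitely many hyperbolic pieces? And does the curvature measure the volume of these pieces?

For closed manifolds, Anderson [An] proposed to read off the decomposition from the negative part of the scalar curvature $s$ alone. His point is that such a one-sided functional does not see positive curvature, so that metrics can be cut and replaced at no cost. We carry this choice of functional over to open manifolds, in the scale-invariant form

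$$\mathcal S_-(g)=\int_M (s^-)^{3/2}\,dV,\qquad s^-=\max(-s,0). \tag{0.1}$$

On a closed 3-manifold, Perelman's work shows that $\inf\mathcal S_-$ is $6^{3/2}$ times the volume of the hyperbolic pieces, cf. [P], [KL], [An2]. This is the sharp 3-dimensional case of Gromov's conjecture [G2] that $\int(s^-)^{n/2}$ bounds the simplicial volume. A proof of that conjecture for closed manifolds of every dimension appears in [O].

The results known to us for open manifolds assume more about the curvature or about the topology.

- Cheeger and Gromov [CG2] find controlled exhaustions when the sectional curvature is bounded.
- Gromov [G1] bounds the simplicial volume under a lower Ricci bound. Bargagnati and Frigerio [BF] deduce that $\mathbb R^3$ is the only contractible 3-manifold with a complete metric of finite volume and Ricci curvature bounded below.
- Jiang and Vargas Pallete [JV] compare volumes on cusped hyperbolic manifolds under $s\ge-6$. They treat equality for metrics that are $C^2$-close to the hyperbolic one or asymptotically cusped.
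- The manifolds with uniformly positive scalar curvature are classified in [BBM], [W]. For $s\geq0$, Chodosh, Lai and Xu [CLX] treat contractible manifolds and handlebodies of bounded geometry. Yan and Zhu have since answered these two questions using level sets of harmonic functions, cf. the account in [CF].

Here we assume only that the metric is complete. To state the results, call a compact 3-manifold *toral* if its boundary consists of spheres and tori. A connected toral manifold is a *Seifert piece* if it is Seifert fibered once its boundary spheres are capped with balls. It is a *hyperbolic piece* if, after capping, its interior has a complete hyperbolic metric of finite volume.

A *geometric decomposition* of $M$ is a locally finite family of disjoint spheres and tori cutting $M$ into Seifert and hyperbolic pieces. The tori may be compressible. Let $\mathcal H(M)\in[0,\infty]$ be the supremum of the total hyperbolic volume of finite disjoint families of $\pi_1$-injective hyperbolic pieces in $M$.

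**Theorem A.** *For a connected, orientable, open 3-manifold $M$, the following are equivalent.*

*(i) $M$ has a complete metric with $\mathcal S_-(g)<\infty$.*

*(ii) $M$ has a complete metric of finite volume with scalar curvature bounded below.*

*(iii) $M$ has a geometric decomposition with finitely many hyperbolic pieces.*

*In this case the decomposition may be chosen so that its hyperbolic pieces are $\pi_1$-injective and have total volume $\mathcal H(M)$.*

Let $\|M\|$ be the locally finite simplicial volume, and let $v_3$ be the volume of the regular ideal tetrahedron.

**Theorem B.** *If $M$ satisfies the conditions of Theorem A, then*

$$\inf_g\,\mathcal S_-(g)=6^{3/2}\,\mathcal H(M), \tag{0.2}$$

*where $g$ ranges over all complete metrics. A metric attaining the infimum either has $s\ge0$, or has constant negative curvature and finite volume. Moreover, every complete orientable open Riemannian 3-manifold satisfies the sharp inequality*

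$$\int_M (s^-)^{3/2}\,dV\ \ge\ 6^{3/2}\,v_3\,\|M\|. \tag{0.3}$$

Thus Gromov's conjecture holds for open 3-manifolds, with the best constant.

**Corollary C.** *Let $(M,g)$ be a complete, connected, orientable, open 3-manifold.*

*(a) If $s\ge0$, then $M$ has a geometric decomposition into Seifert pieces only.*

*(b) Suppose $\mathcal S_-(g)<\infty$. If $M$ is contractible, then $M\cong\mathbb R^3$. If $M$ is the interior of a compact manifold, then that manifold is toral.*

*(c) If $s\ge-6$, then $\operatorname{vol}M\ge\mathcal H(M)$. If the two are equal and finite, then $g$ is hyperbolic.*

When $s\geq 0$, the statements in (b) about contractible manifolds and handlebodies belong to the work cited above. Part (a) restricts all complete 3-manifolds with $s\ge0$. It does not decide which of these graph manifolds actually carry such a metric, and we do not address that question.

The proof has three parts. In §3 we bound the hyperbolic volume in the complement of any compact set. In §4 we show that $M$ is exhausted by toral domains. In §5 a topological argument turns these two facts into a decomposition.

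## 1. Remarks on the Functional.

The remarks below explain the method and its sources. They are not used later.

**(I). (Replacement).** We modify metrics in ways that add only positive curvature, cf. [An, §1(iii)]. We double along mean convex boundaries, replace cusps by tubes, and form connected sums. The use of doubling together with Perelman's theorem comes from Agol, Storm, Thurston and Dunfield [AST]. A boundary suitable for doubling is supplied by one of Gromov's $\mu$-bubbles [G2], chosen as in the shielding argument of [LUY].

**(II). (The exponent).** Anderson works with the $L^2$ norm of $s^-$, normalized by the volume. The conformal estimate in [An, Prop. 3.1] passes through the $L^{3/2}$ norm, and this norm still makes sense when the volume is infinite. By Hölder's inequality it pairs with the $L^3$ norm of a 1-form, so we use 3-harmonic forms.

**(III). (Preferred minimizers).** We minimize a regularized functional and seek estimates independent of the regularizing parameter. In a loosely similar way, Anderson [An] regularizes the metric itself, a role played here by Perelman's theorem. We regularize a closed 1-form, and apply Stern's level set method [St], cf. [AMMO] for $p$-harmonic versions. Spherical level sets contribute with the wrong sign. We remove them by minimizing also over the homology classes of embedded spheres.

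## 2. Background.

All 3-manifolds are smooth and orientable, and $M$ is open and connected. A *domain* is a compact 3-dimensional submanifold with smooth boundary, possibly disconnected. If $W_0\subset\operatorname{int}W$, then $W-W_0$ is the closure of $W\setminus W_0$. A subspace of $Y$ is *essential* if each of its components is $\pi_1$-injective in $Y$. The double of $X$ is $DX$. The mean curvature $H$ of a boundary is taken with respect to the outward normal, so $H=2$ for the unit ball.

We use the following standard facts.

**(T1)** Let $F$ be a closed two-sided surface in the interior of $Y$. If $F$ is essential, so is its complement. Otherwise there is a *compressing disc*: an embedded disc meeting $F$ exactly in its boundary, which is homotopically nontrivial on $F$, cf. [He].

**(T2)** By geometrization, every toral manifold $N$ can be cut along spheres and tori into Seifert pieces and essential hyperbolic pieces. The total volume $V(N)$ of the latter equals $v_3\|N,\partial N\|$, and $V(DN)=2V(N)$. If $N$ is cut along any spheres and tori into parts $N_i$, then

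$$V(N)\le\sum V(N_i), \tag{2.1}$$

with equality when the tori are essential, cf. [G1], [T1], [So]. In particular, disjoint essential hyperbolic pieces in $N$ have total volume at most $V(N)$.

**(T3)** By the Jørgensen–Thurston theorem [T1], the set of values of $V$ is well-ordered. Let $v_0$ be its least positive element.

For a compact Riemannian 3-manifold $X$, put

$$Q_X(\phi)=\int_X\big(8|\nabla\phi|^2+s\phi^2\big)+2\int_{\partial X}H\phi^2 .$$

Both $Q_X(\phi)$ and $\|\phi\|_6$ are unchanged when $(g,\phi)$ is replaced by $(u^4g,\phi/u)$.

**(P)** If $X$ is closed and connected, $B\ge0$, and $Q_X(\phi)\ge-B\|\phi\|_6^2$ for all $\phi$, then $V(X)\le(B/6)^{3/2}$. This is Perelman's bound for the Yamabe invariant, cf. [P], [KL, §93], [An2].

**(M)** Suppose two metrics are glued isometrically along boundary components where $H_1+H_2\ge0$. The result is a uniform limit of smooth metrics $g_\delta$ which agree with it outside the $\delta$-neighborhood of the seam, and whose scalar curvatures are uniformly bounded below [Mi].

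**Lemma 2.1.** *Suppose each component of $X$ has nonempty boundary, and $Q_X(\phi)\ge-\int_Xb\phi^2$ for all $\phi$, where $b\ge0$. Then*

$$V(DX)\le2\cdot6^{-3/2}\int_Xb^{3/2}.$$

*Proof.* We may assume $X$ is connected. With $B=\|b\|_{3/2}$, we have $Q_X(\phi)\ge-B\|\phi\|_6^2$. This inequality is conformally invariant, so we may arrange that $H=0$. Adding the inequalities on the two halves of $DX$ gives $Q(\phi)\ge-2^{2/3}B\|\phi\|_6^2$.

For the metrics $g_\delta$ of (M), Hölder's inequality gives
$$Q_{g_\delta}(\phi)\ge(1-o(1))Q(\phi)-o(1)\|\phi\|_6^2,$$
uniformly in $\phi$. Apply (P) and let $\delta\to0$. ∎

We also need a strict form of (2.1). It goes back to Thurston, and the proof below uses the comparison of cusps and tubes from [AST].

**Lemma 2.2.** *Let $P_1,\dots,P_k$ be disjoint hyperbolic pieces in the interior of a toral manifold $N$, and suppose $G=N-\bigcup P_i$ has $V(G)=0$. If some $P_i$ is not essential in $N$, then $V(N)<\sum V(P_i)$.*

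*Proof.* We first show that $V(P')<V(P)$ whenever $P'$ is a Dehn filling of a hyperbolic piece $P$. We may cap all boundary spheres. In the cusp to be filled, choose a horospherical torus of area $a$. It has mean curvature $2$ and bounds a cusp of volume $a/2$.

The same flat torus, with the filling slope as meridian, bounds a hyperbolic tube of some radius $R$. This tube has boundary mean curvature $\coth R+\tanh R>2$ and volume $\frac a2\tanh R$. Replace the cusp by the tube and smooth by (M). Truncate the other cusps far out, bending them to product collars with bounded curvature. We obtain metrics on $P'$ with
$$\mathcal S_-\le6^{3/2}\big(V(P)-\tfrac a2(1-\tanh R)\big)+o(1).$$
Lemma 2.1, or (P) if $P'$ is closed, now gives $V(P')<V(P)$.

By (T1), the surface $\bigcup\partial P_i$ has a compressing disc, say with boundary on a torus of $\partial P_1$. This torus is essential in $P_1$, so the disc lies in $G$. Transfer a neighborhood of the disc from $G$ to $P_1$. This turns $P_1$ into a punctured Dehn filling $P_1'$. It removes a solid torus summand from $G$, which leaves $V(G)=0$. By (2.1),
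$$V(N)\le V(P_1')+\sum_{i>1}V(P_i)<\sum V(P_i).\qquad∎$$

## 3. Cutting Off the Ends.

In §3 and §4, $g$ is a complete metric on $M$ with $\mathcal S_-(g)<\infty$. Fix a smooth proper function $d\ge0$ with $|\nabla d|\le1$.

The next lemma provides large domains whose boundary is, in effect, mean convex.

**Lemma 3.1.** *For each domain $K$, possibly empty, there is a constant $C_K$, with $C_\emptyset=0$, such that the following holds. Given a compact set $K'\supset K$ and $\varepsilon>0$, there are a domain $\Omega$ containing $K'$ in its interior and a bounded function $\beta\ge0$ on $X=\Omega-K$ with $\|\beta\|_{3/2}\le C_K+\varepsilon$ and*

$$-2\int_{\partial X}H\phi^2\le\int_X\big(4|\nabla\phi|^2+\beta\phi^2\big)\qquad\text{for all }\phi\in H^1(X). \tag{3.1}$$

*Proof.* Fix an exterior collar of $\partial K$. The trace inequality bounds $2\int_{\partial K}|H|\phi^2$ by the integral of $4|\nabla\phi|^2+C\phi^2$ over this collar. This accounts for $C_K$. We treat $\partial\Omega$ in a region disjoint from the collar.

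Choose regular values $a$ and $b>a+3$ of $d$, with $K'$ and the collar contained in $\{d<a\}$. On the band $B=\{a<d<b\}$, let $h=\eta(d)$. Here $\eta$ is smooth, is positive on $(a,a+1)$, tends to $+\infty$ at $a$, and satisfies
$$\eta(t)=-\frac{2\,\xi(t-a-1)}{b-t}\qquad\text{for }t\ge a+1,$$
where $\xi$ is a fixed smooth function rising from $0$ to $1$ on $[0,1]$.

Put $h^-=\max(-h,0)$. On $\{d\ge a+2\}$ we have $2|\nabla h^-|\le(h^-)^2$. On the compact set $\{a+1\le d\le a+2\}$ we have $|\nabla h^-|=O(1/b)$. So for $b$ large,

$$2|\nabla h^-|-(h^-)^2\le\beta_1,\qquad\|\beta_1\|_{3/2}\le\varepsilon, \tag{3.2}$$

for a bounded function $\beta_1\ge0$.

Fix a regular sublevel set $\Omega_0$ of $d$ with boundary in $B$, and minimize
$$\operatorname{area}(\partial\Omega)-\int_B(1_\Omega-1_{\Omega_0})\,h$$
among sets that differ from $\Omega_0$ in a compact subset of $B$. Since $h\to\pm\infty$ at the two ends of the band, a minimizer exists. It is a smooth domain, and $H=h$ on $\partial\Omega$, cf. [G2], [CL, Prop. 12].

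Let $\psi\ge0$ be a Lipschitz function on $\Omega$ with compact support in $B$. Compare $\Omega$ with $\Omega\setminus\{\psi>t\}$ and integrate in $t$. The coarea formula gives
$$\int_{\partial\Omega}\psi\le\int_\Omega\big(|\nabla\psi|+h\psi\big).$$
Take $\psi=h^-\phi^2$ with $\phi$ smooth, and use $4h^-|\phi||\nabla\phi|\le4|\nabla\phi|^2+(h^-)^2\phi^2$. Then
$$2\int_{\partial\Omega}h^-\phi^2\le\int_{\Omega\cap B}\Big(4|\nabla\phi|^2+\big(2|\nabla h^-|-(h^-)^2\big)\phi^2\Big).$$
Since $-H\le h^-$, this and (3.2) give (3.1) for smooth $\phi$. The general case follows by density. ∎

**Proposition 3.2.** *We have $\mathcal H(M)\le6^{-3/2}\mathcal S_-(g)$. Moreover, $\mathcal H(M\setminus K)<\infty$ for every domain $K$.*

*Proof.* Let $P_1,\dots,P_k$ be disjoint hyperbolic pieces that are essential in $M\setminus K$. Apply Lemma 3.1 with $K'$ containing them. By (3.1),
$$Q_X(\phi)\ge-\int_X(s^-+\beta)\phi^2 .$$
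The $P_i$ are essential in $X$, and $DX$ retracts onto $X$. Hence the $P_i$ and their mirror images are essential in $DX$. By (T2) and Lemma 2.1,
$$\sum V(P_i)\le\tfrac12V(DX)\le6^{-3/2}\big(\|s^-\|_{3/2}+C_K+\varepsilon\big)^{3/2}.$$
Let $\varepsilon\to0$, and recall that $C_\emptyset=0$. ∎

## 4. Preferred 1-Forms and the Structure of the Ends.

This section proves the following result.

**Proposition 4.1.** *Every compact subset of $M$ lies in the interior of a toral domain.*

**§4.1.** Fix a nonempty domain $K$, and let $X=\Omega-K$ be as in Lemma 3.1. We identify $H_2(X;\mathbb R)$ with $H^1(X,\partial X;\mathbb R)$. Its classes are represented by closed 1-forms whose pullback to $\partial X$ vanishes. The class $c$ of $\partial K$ is represented by $df_0$, where $f_0$ rises from $0$ to $1$ across a fixed collar of $\partial K$ and equals $1$ beyond it.

Let $S\subset H_2(X;\mathbb R)$ be the span of the classes of embedded spheres, and let $x$ be the Thurston norm [T2]. It is a seminorm which vanishes on $S$, so it is constant on $c+S$. On an integral class, $x$ is the minimum, over embedded oriented representatives, of $-\chi$ summed over the non-spherical components. We will show that $x(c)=0$ for suitable $\Omega$.

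For $\delta>0$ consider
$$\mathcal E(\alpha)=\int_X(|\alpha|^2+\delta^2)^{3/2}.$$
In each class, $\mathcal E$ has a unique minimizer $\alpha$. Locally $\alpha=df$, where $f$ solves a nondegenerate quasilinear elliptic equation and is locally constant on $\partial X$. Hence $\alpha$ is smooth up to the boundary, by [Li] and Schauder theory. The equation says that
$$Z=(|\alpha|^2+\delta^2)^{1/2}\,\alpha^\sharp$$
is divergence free. The flux of $Z$ is a linear functional $\Phi$ on $H_2(X;\mathbb R)$, and

$$\Phi([\alpha'])=\int_X\alpha'(Z) \tag{4.1}$$

for every closed form $\alpha'$ as above.

If $[\alpha]$ is rational, then $m\alpha=d\theta$ for a positive integer $m$ and a map $\theta:X\to\mathbb R/\mathbb Z$ which vanishes on $\partial X$. For almost every $t$, the level set $\Sigma_t=\theta^{-1}(t)$ is a closed surface representing $m[\alpha]$. Let $n(t)$ be the number of its spherical components.

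**Lemma 4.2.** *Given $\delta,\sigma>0$, there is a rational class in $c+S$ whose minimizer $\alpha$ satisfies*

$$\mathcal E(\alpha)\le\mathcal E(df_0)+\sigma,\qquad\int_X|\alpha|^3\le\Phi(c)+\sigma,\qquad\frac1m\int_0^1n(t)\,dt\le\sigma. \tag{4.2}$$

*Proof.* Minimize $\mathcal E$ over all forms with class in $c+S$. By (4.1), the minimizer $\alpha_\infty$ has zero flux on $S$. Choose rational classes in $c+S$ converging to $[\alpha_\infty]$, with minimizers $\alpha_k$. These form a minimizing sequence, so $\alpha_k\to\alpha_\infty$ in $L^3$ by uniform convexity. Hence $Z_k\to Z_\infty$ in $L^{3/2}$, and $\Phi_k|_S\to0$.

The first inequality in (4.2) holds for $k$ large. So does the second, since
$$\int_X|\alpha_k|^3\le\int_X\alpha_k(Z_k)=\Phi_k(c)+\Phi_k([\alpha_k]-c).$$

For the third, fix a norm on $H_2(X;\mathbb R)$. The norm of the class of a surface is at most a constant times its area. Let $\Sigma$ be a spherical component of a regular level set for $\alpha_k$. Then

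$$0<\delta\int_\Sigma|\alpha_k|\le\Phi_k([\Sigma])\le\varepsilon_k\operatorname{area}(\Sigma), \tag{4.3}$$

where $\varepsilon_k\to0$ independently of $\Sigma$. In particular $[\Sigma]$ is a nonzero integral class, so $\operatorname{area}(\Sigma)\ge a_0$ for some $a_0=a_0(X)>0$.

Let $U$ be the union of all such spheres. By (4.3) and the coarea formula,
$$\delta\int_U|\alpha_k|^2\le\varepsilon_k\int_U|\alpha_k|.$$
The Cauchy–Schwarz inequality then gives $\int_U|\alpha_k|\le\varepsilon_k\delta^{-1}\operatorname{vol}X$. By the coarea formula again,
$$\frac1m\int_0^1 n(t)\,dt\le a_0^{-1}\int_U|\alpha_k|\to0.\qquad∎$$

**§4.2.** Next we adapt Stern's inequality [St] to these forms.

**Lemma 4.3.** *Let $\alpha$ be as in Lemma 4.2, and put $w=|\alpha|^{1/2}$. Then $w\in H^1(X)$, and*

$$\int_X\big(6|\nabla w|^2+sw^2\big)+2\int_{\partial X}Hw^2\le-4\pi x(c)+8\pi\sigma. \tag{4.4}$$

*Proof.* Write $\alpha=df$ locally, and put $\rho=|\alpha|$. Where $\rho>0$, let $\nu=\nabla f/\rho$ and $b=\nabla^2f(\nu,\nu)$. Let $A$ and $K_\Sigma$ be the second fundamental form and Gauss curvature of the level sets, and let $\nabla^T$ be their gradient. With $\kappa=\rho^2/(\rho^2+\delta^2)\in[0,1]$, the equation $\operatorname{div}Z=0$ reads

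$$\Delta f=-\kappa b,\qquad\text{so that}\qquad\rho\operatorname{tr}A=\Delta f-b=-(1+\kappa)b. \tag{4.5}$$

Also $\Delta f=0$ where $\rho=0$.

For $\varepsilon>0$, put $\rho_\varepsilon=(\rho^2+\varepsilon^2)^{1/2}$ and
$$Y_\varepsilon=\rho_\varepsilon^{-1}\big(\nabla_{\nabla f}\nabla f-\Delta f\,\nabla f\big).$$
This is a globally defined smooth vector field. Where $\rho=0$, we have $\operatorname{div}Y_\varepsilon=|\nabla^2f|^2/\varepsilon\ge0$. Where $\rho>0$, the Bochner formula gives
$$\operatorname{div}Y_\varepsilon=\frac{D+\rho^2\operatorname{Ric}(\nu,\nu)}{\rho_\varepsilon}+\frac{\varepsilon^2}{\rho_\varepsilon^3}\big(|\nabla\rho|^2+\kappa b^2\big),$$
where
$$D=|\nabla^2f|^2-(\Delta f)^2-|\nabla\rho|^2+b\Delta f=|\nabla^T\rho|^2+\rho^2|A|^2-\rho\,(\operatorname{tr}A)\,\Delta f .$$
By (4.5) and $|A|^2\ge\frac12(\operatorname{tr}A)^2$, we have $D\ge\frac12(1-\kappa^2)b^2\ge0$.

On $\partial X$ the function $f$ is locally constant, so the outward normal component of $Y_\varepsilon$ is $-H\rho^2/\rho_\varepsilon$. The divergence theorem and Fatou's lemma now give

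$$\int_{\{\rho>0\}}\frac{D+\rho^2\operatorname{Ric}(\nu,\nu)}{\rho}\le-\int_{\partial X}H\rho. \tag{4.6}$$

The Gauss equation is $2\operatorname{Ric}(\nu,\nu)=s-2K_\Sigma+(\operatorname{tr}A)^2-|A|^2$. Together with (4.5), it gives
$$2D+2\rho^2\operatorname{Ric}(\nu,\nu)\ge2|\nabla^T\rho|^2+\tfrac12(1+\kappa)(3-\kappa)b^2+\rho^2(s-2K_\Sigma).$$
Since $\frac12(1+\kappa)(3-\kappa)\ge\frac32$, the first two terms on the right sum to at least $\frac32|\nabla\rho|^2$.

The integrand in (4.6) is bounded below by a multiple of $-\rho$. We may therefore apply the coarea formula, and then the Gauss–Bonnet theorem on each regular level set. This yields
$$\int_{\{\rho>0\}}\Big(\frac32\frac{|\nabla\rho|^2}{\rho}+s\rho\Big)+2\int_{\partial X}H\rho\le\frac{4\pi}m\int_0^1\chi(\Sigma_t)\,dt .$$
By definition of the Thurston norm, $\chi(\Sigma_t)\le2n(t)-m\,x(c)$. Also $|\nabla\rho|^2/\rho=4|\nabla w|^2$ where $\rho>0$. Thus the Lipschitz functions $(w-\varepsilon)_+$ are bounded in $H^1$, so $w\in H^1(X)$. Now (4.4) follows from (4.2). ∎

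**§4.3. Proof of Proposition 4.1.**

We may assume that the given compact set is a nonempty domain $K$. For large $j$, apply Lemma 3.1 with $K'=\{d\le2j\}$ and $\varepsilon=1$, obtaining $X_j=\Omega_j-K$. Choose $\delta_j\to0$ with $\delta_j^3\operatorname{vol}X_j\le1$, and apply Lemma 4.2 with $\sigma=1/j$. Below, $C$ denotes constants independent of $j$.

By (4.2), $\int w_j^6\le C$. By (4.4), (3.1) and Hölder's inequality,

$$2\int|\nabla w_j|^2+4\pi x_j(c)\le\int(s^-+\beta_j)w_j^2+\frac{8\pi}j\le C\|w_j\|_6^2+\frac{8\pi}j. \tag{4.7}$$

In particular $\|\nabla w_j\|_2\le C$.

We claim that these bounds force $\Phi_j(c)\to0$. Fix $\eta>0$ and put $w_0=\eta e^{-1/\eta}$. Define
$$\Theta(w)=\min\big(1,\max(0,\,1+\eta\log(w/\eta))\big).$$
Then $\Theta=0$ for $w\le w_0$, $\Theta=1$ for $w\ge\eta$, and $|\Theta'|\le\eta/w$. Let $\zeta_j$ equal $1$ on $\{d\le j\}$ and $0$ on $\{d\ge2j\}$, with $|\nabla\zeta_j|\le1/j$.

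For $j$ large we have $\delta_j\le w_0^2$. Hence $|Z_j|\le2w_j^4$ wherever $w_j\ge w_0$. Apply the divergence theorem to $\Theta(w_j)\zeta_jZ_j$. If $e$ is the unit normal of $\partial K$, we obtain
$$\Big|\int_{\partial K}\Theta(w_j)\langle Z_j,e\rangle\Big|\le2\eta\int w_j^3|\nabla w_j|+\frac2{j\,w_0^2}\int w_j^6\le C\eta+\frac C{j\,w_0^2}.$$
Where $\Theta(w_j)<1$ we have $w_j<\eta$, and so $|Z_j|\le2\eta^4$. Therefore
$$\limsup_j|\Phi_j(c)|\le C\eta+2\eta^4\operatorname{area}(\partial K).$$
Since $\eta$ is arbitrary, the claim follows.

By (4.2), $\int w_j^6\to0$. Then (4.7) gives $x_j(c)\to0$. As $x_j(c)$ is an integer, it vanishes for $j$ large.

Thus $\partial K$ is homologous in $X_j$ to an embedded surface $F$ consisting of spheres and tori. Every path in $X_j$ from $\partial K$ to $\partial\Omega_j$ has intersection number one with $F$, and so meets $F$. Remove a thin open neighborhood of $F$ from $\Omega_j$. The remaining components which meet $K$ form the required toral domain. ∎

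## 5. Construction of the Decomposition.

The rest of the argument is topological. We use only two properties of $M$: every compact set lies in the interior of a toral domain, and $\mathcal H(M\setminus K)<\infty$ for every domain $K$. Compressing boundaries in the complement of a fixed compact set, as we do below, is the method of end reduction of Brin and Thickstun [BT].

**Lemma 5.1.** *Let $W_0$ be a toral domain, possibly empty, and let $K$ be a domain containing $W_0$ in its interior. There is a toral domain $W$ containing $K$ in its interior such that:*

*(a) $\mathcal H(M\setminus W)=0$;*

*(b) the hyperbolic pieces of $W-W_0$ given by (T2) are essential in $M\setminus W_0$.*

*Proof.* Put $U=M\setminus K$. Choose a finite disjoint family of hyperbolic pieces, essential in $U$, of total volume greater than $\mathcal H(U)-v_0$. Let $\mathcal P$ be their union. By (T3),

$$\text{no hyperbolic piece that is essential in }U\text{ is disjoint from }\mathcal P. \tag{5.1}$$

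Let $\mathcal F$ be the set of toral domains that contain $K\cup\mathcal P$ in their interior and whose boundary is essential in $U$. If $W\in\mathcal F$, then $M\setminus W$ is essential in $U$ by (T1). So (5.1) implies (a) for every $W\in\mathcal F$.

*Compression.* Let $E$ be either $K\cup\mathcal P$ or a member of $\mathcal F$. Let $W''$ be any toral domain containing $E$ in its interior. We claim there is $W'\in\mathcal F$, containing $E$ in its interior, with the following property: every loop in $E\setminus W_0$ which is null-homotopic in $W''-W_0$ is null-homotopic in $W'-W_0$.

By (T1), $M\setminus E$ is essential in $U$. So if $\partial W''$ is not essential in $U$, it is not essential in $M\setminus E$, and it has a compressing disc there. If the disc lies outside $W''$, add a neighborhood of it to $W''$. If it lies inside, remove a neighborhood of it.

The first operation enlarges $W''-W_0$. The second replaces $W''-W_0$ by a submanifold that is essential in it. In both cases the loops in question remain null-homotopic. Each operation replaces a boundary torus by a sphere, so the process stops at a member of $\mathcal F$. This proves the claim, and shows that $\mathcal F\ne\emptyset$.

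*Minimization.* By (T3), we may choose $W\in\mathcal F$ minimizing $V(W-W_0)$. Let $P_1,\dots,P_k$ be the hyperbolic pieces of $W-W_0$. Shrink them slightly so that they are disjoint and lie in its interior.

Suppose (b) fails. Then a nontrivial loop in some $P_i$ is null-homotopic in $M\setminus W_0$. It is therefore null-homotopic in $W''-W_0$ for a large toral domain $W''$. By the claim, it is null-homotopic in $W'-W_0$ for some $W'\in\mathcal F$ containing $W$ in its interior.

The shell $W'-W$ is essential in $U$ and disjoint from $\mathcal P$. Hence $V(W'-W)=0$ by (5.1). By (2.1), the complement of $\bigcup P_i$ in $W'-W_0$ also has $V=0$. Lemma 2.2 now gives
$$V(W'-W_0)<\sum V(P_i)=V(W-W_0),$$
which contradicts the choice of $W$. ∎

**Proposition 5.2.** *$M$ has a geometric decomposition whose hyperbolic pieces are finite in number and essential in $M$.*

*Proof.* Start with $W_0=\emptyset$ and apply Lemma 5.1 repeatedly, with domains $K$ exhausting $M$. We obtain an exhaustion $W_1\subset W_2\subset\cdots$ by toral domains.

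By (b), the hyperbolic pieces of $W_1$ are essential in $M$. For $j\ge1$, any hyperbolic piece of $W_{j+1}-W_j$ would be essential in $M\setminus W_j$. By (a) there are none. Decompose $W_1$ and all the shells by (T2). ∎

## 6. Model Metrics and Proofs of the Main Results.

It remains to construct metrics from a decomposition. The models are the familiar ones: cusps, collapsed graph manifolds and thin necks, as in [An, §6].

**Proposition 6.1.** *Suppose $M$ has a geometric decomposition with finitely many hyperbolic pieces, of total volume $v$. For each $\varepsilon>0$, $M$ has a complete metric of finite volume, with scalar curvature bounded below, such that $\mathcal S_-(g)\le6^{3/2}v+\varepsilon$.*

*Proof.* Cap the boundary spheres of the pieces. Below, $C$ is a universal constant.

Give each hyperbolic piece its hyperbolic metric. Truncate the cusps far out and bend them to flat product collars, keeping the curvature bounded by $C$. The modified regions have arbitrarily small volume.

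By shrinking the fibers [CG1], give each Seifert piece a metric with curvature bounded by $C$, flat product collars, and arbitrarily small volume. In both cases the boundary tori may be given arbitrarily small area.

Each torus of the decomposition now carries two flat metrics, of areas $a_0$ and $a_1$. Join them by a cylinder $dt^2+\gamma_t$ of length at least $1$, where each $\gamma_t$ is flat. To do so, shrink the metric exponentially from both ends, and change the conformal class at bounded speed once the area is small enough. The cylinder has curvature bounded by $C$ and volume at most $C(a_0+a_1)$.

For each sphere of the decomposition, form the connected sum as in [GL], [Ko], including a thin round cylinder of length $1$. This lowers the scalar curvature bound by at most $1$, and the new region has arbitrarily small volume.

Choose all these small volumes to have sum at most $\varepsilon'$. The resulting metric on $M$ has $s\ge-C$. Outside a set of volume $\varepsilon'$, it is hyperbolic with volume at most $v$. Hence $\mathcal S_-(g)\le6^{3/2}v+C\varepsilon'$. A divergent curve crosses infinitely many of the cylinders, so the metric is complete. ∎

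**Proof of Theorem A.** Clearly (ii) implies (i). By Propositions 3.2, 4.1 and 5.2, (i) implies (iii), with essential hyperbolic pieces. By Proposition 6.1, (iii) implies (ii).

Let $v$ be the total volume of the hyperbolic pieces in Proposition 5.2. Since they are essential, $v\le\mathcal H(M)$. Propositions 3.2 and 6.1 give

$$6^{3/2}\mathcal H(M)\le\inf_g\mathcal S_-(g)\le6^{3/2}v. \tag{6.1}$$

Hence $v=\mathcal H(M)$. ∎

**Proof of Theorem B.** Formula (0.2) follows from (6.1).

Suppose $g$ attains the infimum. Since $t\mapsto(t^-)^{3/2}$ is $C^1$, the functional $\mathcal S_-$ is differentiable under compactly supported variations, and $g$ is a critical point. Put $\psi=(s^-)^{1/2}\in L^3(M)$.

Under the variation $(1+t\phi)g$, we have $s'=-s\phi-2\Delta\phi$ and $dV'=\frac32\phi\,dV$. Therefore
$$0=\mathcal S_-'=3\int_M\psi\,\Delta\phi .$$
So $\psi$ is harmonic, and it is constant by Yau's $L^p$ Liouville theorem [Y].

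If $\psi=0$, then $s\ge0$. Otherwise $s$ is a negative constant and the volume is finite. A general compactly supported variation $g+tk$ then gives
$$0=\tfrac32\psi\int_M\big\langle\operatorname{Ric}-\tfrac s3g,\,k\big\rangle .$$
Thus $g$ is Einstein, and so has constant curvature.

To prove (0.3), we may assume $\mathcal S_-(g)<\infty$. Take the decomposition of Theorem A, with pieces $N_i$. Spheres and tori have amenable fundamental groups. Hence each $N_i$ has relative fundamental cycles of nearly minimal norm whose boundaries have arbitrarily small norm [G1]. On each sphere or torus, the difference of the two boundary cycles bounds a chain of norm at most a constant times its own [MM]. Summing, with summable errors, gives locally finite fundamental cycles of $M$. This shows that
$$v_3\|M\|\le\sum_i v_3\|N_i,\partial N_i\|=\mathcal H(M),$$
and (0.3) follows from (0.2). Equality holds in (0.3) for hyperbolic metrics of finite volume. ∎

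**Proof of Corollary C.** (a) If $s\ge0$, then $\mathcal H(M)=0$ by (0.2). So the decomposition of Theorem A has no hyperbolic pieces.

(b) By [BF], a contractible open 3-manifold other than $\mathbb R^3$ has $\|M\|=\infty$. This is excluded by (0.3).

Suppose $M$ has an end $\Sigma\times[0,\infty)$, where $\Sigma$ has genus at least $2$. The boundary of a large domain has a component in this end which projects to $\Sigma$ with nonzero degree. Such a component is neither a sphere nor a torus, contradicting Proposition 4.1.

(c) We may assume that the volume is finite. Then
$$6^{3/2}\operatorname{vol}M\ge\mathcal S_-(g)\ge6^{3/2}\mathcal H(M).$$
If equality holds throughout, then $s\equiv-6$ and $g$ attains the infimum in (0.2). By Theorem B, $g$ is hyperbolic. ∎
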